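\documentclass[12pt,a4paper]{amsart}
\usepackage{mathtools,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\E}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dimv}{\underline\dim}

\begin{document}
\title{The Deligne--Simpson Problem with irregular singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given formal types at finitely many points of a compact Riemann surface, we determine when they are realised by an irreducible connection. The singularities may be irregular and ramified, and there is no genericity assumption. The answer, in terms of the roots of a quiver, extends the theorem of Crawley-Boevey and Hubery and proves a conjecture of Boalch. We also find the dimension vectors of the simple modules for all multiplicative preprojective algebras over algebraically closed fields, which solves the original Deligne--Simpson problem in every characteristic.
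\end{abstract}
\maketitle

\section{Introduction}

The Deligne--Simpson problem asks for an irreducible solution of $A_1\cdots A_k=1$ with the $A_i$ in given conjugacy classes of $\GL_n(\C)$. Equivalently, it asks for an irreducible connection on a punctured projective line with given regular singularities. Crawley-Boevey \cite{CBipb} proposed a criterion. It was shown to be sufficient by Crawley-Boevey and Shaw \cite{CBS}, and necessary by Crawley-Boevey and Hubery \cite{CBH} and independently by Shu \cite{Shu}; see also \cite{Hen}. Here we solve the problem for arbitrary singularities, on any curve.

Let $X$ be a compact Riemann surface of genus $g_X$ and let $D\subset X$ be finite and non-empty. At a point of $D$, let $1/z$ be a local coordinate. An \emph{exponent} is a finite sum $\sum c_sz^s$ over positive rational numbers $s$. A \emph{formal type} of rank $n\ge1$ consists of a finite Galois-stable set $\E$ of exponents and, for each orbit $i$ in $\E$, a conjugacy class $C_i\subseteq\GL_{m_i}(\C)$, the formal monodromy. We require $n=\sum r_im_i$, where $r_i$ is the size of the orbit. By the Hukuhara--Turrittin--Levelt theorem these data classify formal connections. We allow $m_i=0$, so we may assume that $\E$ is closed under deleting the lowest term of an exponent. Regular singularities have $\E=\{0\}$.

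Fix a formal type of rank $n$ at each point of $D$, and let $i$ run through the orbits at all of these points. Choose $\xi_{i1},\dots,\xi_{iw_i}\in\C^*$, with $w_i\ge1$, such that $\prod_j(A_i-\xi_{ij})=0$ for $A_i\in C_i$.

Our quiver is assembled from the following pieces. Given coprime positive integers $a,r$, write $r=ka+b$ with $1\le b\le a$. The quiver $G(a,r)$ consists of a chain
\[ V=V_0\longleftarrow V_1\longleftarrow\cdots\longleftarrow V_{k+1}=U \]
and one more vertex $W$, with $b$ arrows $W\to V$, with $a-b$ arrows $V_1\to W$, and with $(b-1)(a-b-1)/2$ loops at $W$. We define recursively what it means to \emph{attach} $\E$ to a vertex $V$.

(a) If $\E=\{0\}$, coming from the orbit $i$, we give $V$ the label $[i,0]$ and add an arm $[i,0]\leftarrow[i,1]\leftarrow\cdots\leftarrow[i,w_i-1]$.

(b) Otherwise let $s=a/r$ be the largest degree occurring in $\E$, and let $c$ be a coefficient of $z^s$ of largest absolute value. We add a copy of $G(a,r)$ at $V$. To $W$ we attach the set $\E_W$ of all $f-cz^s$, where $f\in\E$ has leading term $cz^s$, regarded as exponents in the variable $z^{1/r}$. To $U$ we attach the set $\E_U$ of those $f\in\E$ which do not have leading term conjugate to $cz^s$.

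Let $Q$ be obtained from a vertex $*$ with $g_X$ loops by attaching to $*$ the set of exponents at each point of $D$. Let $I$ be its vertex set, and let $\Gamma\subseteq\Z^I$ be the lattice defined by the equations
\begin{equation}\label{e:lattice}
\beta_V=r\beta_W+\beta_U,\qquad \beta_{V_j}=\beta_{V_{j+1}}+a\beta_W\quad(1\le j\le k)
\end{equation}
for all the pieces $G(a,r)$. There is a unique $\alpha\in\Gamma$ with $\alpha_{i0}=m_i$ and $\alpha_{ij}=\rank(A_i-\xi_{i1})\cdots(A_i-\xi_{ij})$, and it has $\alpha_*=n$. With the convention $\beta_{iw_i}=0$ we put
\[ \xi^{[\beta]}=\prod_i(-1)^{(r_i-1)\beta_{i0}}\prod_{j=1}^{w_i}\xi_{ij}^{\beta_{i,j-1}-\beta_{ij}}. \]
For any quiver we write $\langle\beta,\gamma\rangle=\sum_v\beta_v\gamma_v-\sum_{v\to v'}\beta_v\gamma_{v'}$ for the Euler form, $(-,-)$ for its symmetrisation, and $p(\beta)=1-\langle\beta,\beta\rangle$. Roots are as in \cite{Kac}. Our main result is the following.

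\begin{thm}\label{t:main}
There is an irreducible algebraic connection on $X\setminus D$ with the given formal types if and only if $\alpha$ is a positive root for $Q$, $\xi^{[\alpha]}=1$, and $p(\alpha)>p(\beta)+p(\gamma)+\cdots$ whenever $\alpha=\beta+\gamma+\cdots$ is a sum of two or more positive roots which lie in $\Gamma$ and satisfy $\xi^{[\beta]}=\xi^{[\gamma]}=\cdots=1$.
\end{thm}

For regular singularities on $\PP^1$ the quiver is star-shaped and $\Gamma=\Z^I$, and this is \cite[Theorem 1.1]{CBH}. Another special case, explained in section~\ref{s:dsp}, is Boalch's conjecture \cite[Conjecture 11.4]{Bo}. Previously the additive problem, for unramified connections on the trivial bundle, was solved by Boalch \cite{Bosl} in special cases and by Hiroe \cite{Hi} in general. For ramified singularities there is Arinkin's algorithm for rigid connections \cite{Ar}, and there are solutions for one isoclinic and one regular singularity \cite{KLMNS,JY,KW}. The last two papers treat other reductive groups, which we do not consider. For $a\ge r$ the pieces $G(a,r)$ are modelled on the diagrams of Boalch and Yamakawa \cite{BY}.

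Since $Q$ has loops and cycles, we need an existence theorem which goes beyond star-shaped quivers. For a quiver with vertex set $I$, a field $K$ and $q\in(K^*)^I$, put $q^\beta=\prod_vq_v^{\beta_v}$. Let $R_q^+$ be the set of positive roots with $q^\beta=1$. Let $\Sigma_q$ be the set of $\alpha\in R_q^+$ such that $p(\alpha)>p(\beta)+p(\gamma)+\cdots$ for every decomposition of $\alpha$ into two or more elements of $R_q^+$.

\begin{thm}\label{t:quiver}
Let $Q$ be any finite quiver and $K$ any algebraically closed field. The multiplicative preprojective algebra $\Lambda^q(Q)$ has a simple module of dimension vector $\alpha$ if and only if $\alpha\in\Sigma_q$. In this case $\Rep(\Lambda^q,\alpha)$ is irreducible.
\end{thm}

It follows that \cite[Theorem 1.1]{CBH} holds for $\GL_n(K)$. We deduce the necessity in Theorem~\ref{t:quiver} from \cite{CBH}. The sufficiency comes from counting points, a method used for character varieties in \cite{HLR,Sco} and in Shu's proof that complex tame character varieties are irreducible \cite{Shu2}. To pass from Stokes data to quivers we run the Euclidean algorithm on the slope $a/r$, using the three constructions in section~\ref{s:moves}.

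\section{Eliminating vertices}

We use Kac's theorem \cite{Kac}. The number $A_\alpha(u)$ of absolutely indecomposable representations of dimension vector $\alpha$ over $\FF_u$ is a polynomial in $u$. It is monic of degree $p(\alpha)$ if $\alpha$ is a positive root, and is zero otherwise. We write $\epsilon_v$ for the coordinate vectors.

Suppose we choose some arrows $v_1\to v,\dots,v_l\to v$ of $Q$, with all $v_j\ne v$. To \emph{eliminate} $v$ we delete it and the chosen arrows, and treat it as $v_1\oplus\dots\oplus v_l$ in all other arrows. Thus an arrow with one end at $v$ becomes $l$ arrows, and a loop at $v$ becomes $l^2$ arrows. Call the result $Q'$. Roots do not depend on orientation, so we may reverse arrows beforehand. The next proof uses a device of Wiedemann \cite{Wie}.

\begin{lem}\label{l:elim}
Suppose that $\beta\in\N^I$ has $\beta_v=\sum_j\beta_{v_j}$, and let $\beta'$ be its restriction to $Q'$. Then $p(\beta)=p(\beta')$, and $\beta$ is a root if and only if $\beta'$ is.
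\end{lem}

\begin{proof}
The first claim is immediate. Representations of $Q'$ are the same as representations $M$ of $Q$ for which $\bigoplus_jM_{v_j}\to M_v$ is invertible. If this map has corank $c>0$, insert a new vertex carrying its image. We obtain a representation of a larger quiver which determines $M$ and has the same endomorphisms, and whose dimension vector $\beta^c$ has $p(\beta^c)=p(\beta)-c^2$. Hence $A_{\beta'}(u)\le A_\beta(u)\le A_{\beta'}(u)+\sum_{c>0}A_{\beta^c}(u)$, and we compare degrees.
\end{proof}

\begin{lem}\label{l:string}
Let $\rho$ be a real root and $j\in\Z$. If $(\beta,\rho)=0$ and $\beta-j\rho$ is a root, then $\beta$ is a root or zero.
\end{lem}

\begin{proof}
By Lemma~\ref{l:elim} we may subdivide any loops, and so work in a Kac--Moody root system. Reflecting in $\rho$ shows that $\beta+j\rho$ is a root, and $\rho$-strings are unbroken \cite[Proposition 5.1]{Kacbook}.
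\end{proof}

\section{Multiplicative preprojective algebras}\label{s:mpa}

A module for $\Lambda^q=\Lambda^q(Q)$ consists of a vector space at each vertex and maps $x,x^*$ for each arrow $x$, with $1+xx^*$ invertible. The arrow contributes a \emph{factor} $1+xx^*$ at its head and a factor $(1+x^*x)^{-1}$ at its tail. The product of the factors at $v$, in a fixed order, must be $q_v$. All our modules are finite dimensional.

The following facts hold in any characteristic \cite[Theorems 1.4, 1.6--1.8 and 1.10]{CBS}. The algebra is independent of the orientation and the ordering. Simple modules have dimension vectors in $R^+_q$, and
\begin{equation}\label{e:ext}
\dim\Ext^1(M,N)=\dim\Hom(M,N)+\dim\Hom(N,M)-(\dimv M,\dimv N).
\end{equation}
If $v$ is loopfree and $q_v\neq1$, there is an equivalence from $\Lambda^q$-modules to $\Lambda^{q'}$-modules acting as the reflection $s_v$ on dimension vectors, where $(q')^{\beta}=q^{s_v\beta}$. Finally, let $K$ be algebraically closed, and for $Y\subseteq\Rep(\Lambda^q,\alpha)$ put
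\[ d(Y)=\dim Y-\alpha\cdot\alpha+\langle\alpha,\alpha\rangle. \]
Then every irreducible component has $d\ge p(\alpha)$, with equality if it contains a simple module.

The next result is \cite[Corollary 7.3]{CBS}, where the characteristic is zero. We recall the argument, from \cite[\S6]{CBn}, to show that this is not needed.

\begin{lem}\label{l:bound}
The set of modules in $\Rep(\Lambda^q,\alpha)$ whose distinct composition factors have dimension vectors $\beta_1,\dots,\beta_l$ has $d\le\sum_jp(\beta_j)$. Thus, if $\alpha\in\Sigma_q$, the simple modules are dense.
\end{lem}

\begin{proof}
The composition factors depend on at most $\sum2p(\beta_j)$ parameters, so we fix them and show that $d\le-\sum p(\beta_j)$. Each module has a filtration in which $M_s/M_{s-1}\cong T^{m_s}$ for some simple $T$, with $m_s=\dim\Hom(M_s,T)>0$. Fix the sequence of simples and multiplicities.

Let $\beta=\dimv T$ and $\gamma=\dimv M_{s-1}$. By \eqref{e:ext} the cocycles for extensions of $T^{m_s}$ by $M_{s-1}$ form a space of dimension $m_s(\beta\cdot\gamma-(\beta,\gamma)+\dim\Hom(M_{s-1},T))$. The resulting block triangular modules are permuted by a group of dimension $\gamma\cdot\gamma+m_s\beta\cdot\gamma+m_s^2$. So step $s$ increases $d$ by at most
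\[ m_s\dim\Hom(M_{s-1},T)-m_s^2p(\beta). \]
If $p(\beta)=0$, then $\Ext^1(T,T)=0$, so $\Hom(M_{s-1},T)=0$. Otherwise let $n_1,n_2,\dots$ be the multiplicities at the steps involving $T$, and let $n_0=0$. At the $j$th such step $\dim\Hom(M_{s-1},T)\le n_{j-1}$. Together these steps contribute at most $\sum n_jn_{j-1}-p(\beta)\sum n_j^2\le-p(\beta)$.
\end{proof}

\begin{prop}\label{p:count}
Let $q$ be defined over a finite field, and for its extensions $\FF_u$ put $Z_\beta=u^{\langle\beta,\beta\rangle}|\Rep(\Lambda^q,\beta)(\FF_u)|/|\GL(\beta,\FF_u)|$. If $\alpha\in\Sigma_q$, then $Z_\alpha\sim u^{p(\alpha)}$ as $u\to\infty$.
\end{prop}

\begin{proof}
This is clear if $\alpha=\epsilon_v$ with $v$ loopfree. Otherwise, suppose that $(\alpha,\epsilon_v)>0$. The decomposition $\alpha=s_v\alpha+\epsilon_v+\dots+\epsilon_v$ shows that $q_v\ne1$. The reflection functor preserves $Z_\alpha$, and $s_v\alpha\in\Sigma_{q'}$. We may therefore assume that $\alpha$ lies in the fundamental region.

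\emph{A product formula.} For an irreducible character $\phi$ of $\GL_n(\FF_u)$, let $\omega_\phi$ be its central character and $\delta(\phi)=\phi(1)/|\GL_n(\FF_u)|$. The distribution of $(1+xx^*,1+x^*x)$ is invariant under conjugating either entry, so Frobenius' formula gives
\[ Z_\beta=u^{\langle\beta,\beta\rangle}\sum_{(\phi_v)}\prod_v\frac{\delta(\phi_v)^2}{\omega_{\phi_v}(q_v)}\prod_{v\to v'}S(\phi_{v'},\phi_v), \]
where
\[ S(\phi,\psi)=\sum_{x,x^*}\frac{\phi(1+xx^*)\,\overline{\psi(1+x^*x)}}{\phi(1)\psi(1)}. \]
Fix an $n\times m$ matrix $x$ of rank $j$. In suitable bases $1+xx^*=\left(\begin{smallmatrix}B&*\\0&1\end{smallmatrix}\right)$ and $1+x^*x=\left(\begin{smallmatrix}B&0\\ *&1\end{smallmatrix}\right)$ with $B\in\GL_j$, and each such pair occurs $u^{(n-j)(m-j)}$ times. Summing over the starred blocks gives parabolic restriction, and summing over $B$ then gives
\[ S(\phi,\psi)=\sum_ju^{(n-j)(m-j)}\sum_{\nu,\kappa,\kappa'}c^\phi_{\nu\kappa}c^\psi_{\nu\kappa'}\frac{\delta(\kappa)\delta(\kappa')}{\delta(\phi)\delta(\psi)}. \]
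Here $\nu,\kappa,\kappa'$ are irreducible characters of $\GL_j,\GL_{n-j},\GL_{m-j}$, and the $c$'s are multiplicities in parabolic induction.

We now use \cite[Chapter IV]{Mac}. A character $\phi$ is given by a partition $\lambda(\theta)$ for each Frobenius orbit $\theta$ of size $e=e(\theta)$ of characters of $\FF_{u^e}^*$. Parabolic induction is multiplication of Schur functions, separately for each $\theta$. Writing $s_\lambda[u]=s_\lambda(u^{-1/2},u^{-3/2},\dots)$, we have
\[ \omega_\phi=\prod_\theta\theta^{|\lambda(\theta)|}\big|_{\FF_u^*},\qquad \delta(\phi)=u^{-n^2/2}\prod_\theta s_{\lambda(\theta)}[u^{e(\theta)}]. \]
The explicit powers of $u$ in each term of $S(\phi,\psi)$ combine to $u^{nm}$, so they all cancel in $Z_\beta$. Thus, with variables $y_v$,
\[ \sum_\beta Z_\beta y^\beta=\prod_\theta\Omega\bigl(u^{e(\theta)};(\theta(q_v)^{-1}y_v^{e(\theta)})_v\bigr), \]
where
\[ \Omega(u;y)=\sum_{(\lambda_v)}\prod_vs_{\lambda_v}[u]^2y_v^{|\lambda_v|}\prod_{v\to v'}\sum_\nu\frac{s_{\lambda_v/\nu}[u]s_{\lambda_{v'}/\nu}[u]}{s_{\lambda_v}[u]s_{\lambda_{v'}}[u]}. \]
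Write $\log\Omega=\sum_\beta P_\beta(u)y^\beta$, and put $E_\beta(u)=(u-1)\sum_{e\mid\beta}\frac{\mu(e)}eP_{\beta/e}(u^e)$. For $c\in\FF_u^*$, the sum of $\theta(c)^{-1}$ over the orbits of size $e$ is $\frac1e\sum\mu(e/f)(u^f-1)$, taken over the $f\mid e$ with $c^{e/f}=1$. Hence the coefficient of $y^\alpha$ in $\log\sum Z_\beta y^\beta$ is
\begin{equation}\label{e:log}
\sum_{f\mid\alpha,\ q^{\alpha/f}=1}\tfrac1fE_{\alpha/f}(u^f).
\end{equation}

\emph{Leading terms.} The tableau with columns $1,2,\dots$ shows that $s_{\lambda/\nu}[u]\sim u^{-\sum_j(\lambda'_j-\nu'_j)^2/2}$. So the sum over $\nu$ in $\Omega$ is dominated by $\nu=\lambda_v\cap\lambda_{v'}$, and the term of $\Omega$ indexed by $(\lambda_v)$ has coefficient asymptotic to $u^{-\sum_j\langle\gamma^j,\gamma^j\rangle}$. Here $\gamma^j_v$ is the length of column $j$ of $\lambda_v$. Hua's formula \cite{Hua} says that $E_\beta$ becomes $A_\beta$ if this coefficient is replaced by
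\[ u^{-\sum_j\langle\gamma^j,\gamma^j\rangle}\prod_{v,j}\prod_{l=1}^{\gamma^j_v-\gamma^{j+1}_v}(1-u^{-l})^{-1}, \]
which has the same leading term.

If $\beta$ is in the fundamental region and $0\le\gamma\le\beta$, then, summing over the support of $\beta$,
\[ (\gamma,\beta-\gamma)=\sum_v(\beta,\epsilon_v)\frac{\gamma_v(\beta_v-\gamma_v)}{\beta_v}-\sum_{v\to v'}\beta_v\beta_{v'}\Bigl(\frac{\gamma_v}{\beta_v}-\frac{\gamma_{v'}}{\beta_{v'}}\Bigr)^2\le0. \]
This gives Kac's inequality $\langle\beta,\beta\rangle\le\sum\langle\gamma^j,\gamma^j\rangle$ for any decomposition $\beta=\sum\gamma^j$ in $\N^I$. So every term in the expansions of $E_\beta$ and $A_\beta$ is $O(u^{p(\beta)})$, and corresponding terms are asymptotic. By Kac's theorem $E_\beta\sim u^{p(\beta)}$.

This applies to each $\alpha/f$. As $\alpha\in\Sigma_q$, the terms of \eqref{e:log} with $f>1$ have $fp(\alpha/f)<p(\alpha)$, so \eqref{e:log} is asymptotic to $u^{p(\alpha)}$. It differs from $Z_\alpha$ by a linear combination of products $Z_\beta Z_\gamma\cdots$ for non-trivial decompositions $\alpha=\beta+\gamma+\cdots$. These are $o(u^{p(\alpha)})$ by Lemma~\ref{l:bound}, again because $\alpha\in\Sigma_q$.
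\end{proof}

We shall also \emph{split} vertices. Choose some consecutive factors at $v$, and form $\hat Q$ by moving the corresponding ends of arrows to a new vertex $\hat v$ and adding an arrow $\hat v\to v$. Let $\hat q$ agree with $q$ elsewhere and satisfy $\hat q_v\hat q_{\hat v}=q_v$. Then $\Lambda^q(Q)$-modules $M$ are equivalent to $\Lambda^{\hat q}(\hat Q)$-modules $\hat M$ in which the new arrow is invertible. Namely, we take the new arrow to be $1$ and its reverse to be $\hat q_{\hat v}^{-1}g-1$, where $g$ is the product of the chosen factors. We write $\beta\mapsto\hat\beta$ for the effect on dimension vectors. Thus $\Rep(\Lambda^q,\alpha)\times\GL_{\alpha_v}$ is an open subset of $\Rep(\Lambda^{\hat q},\hat\alpha)$. Read backwards, this contracts an invertible arrow.

\begin{proof}[Proof of Theorem~\ref{t:quiver}]
Let $\alpha\in\Sigma_q$. Consider the subring of $K$ generated by the $q_v^{\pm1}$ and the inverses of the non-zero elements $q^\beta-1$ with $0\le\beta\le\alpha$. At each closed point of its spectrum the residue field is finite and we still have $\alpha\in\Sigma_q$. By Proposition~\ref{p:count}, the Lang--Weil estimate and the lower bound on the dimension of components, the fibre of $\Rep(\Lambda^q,\alpha)$ there is non-empty and geometrically irreducible. This is a constructible condition, so it holds at the generic point. Simple modules exist by Lemma~\ref{l:bound}.

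For $K=\C$ the converse is \cite[Theorem 7.5]{CBH}. Its proof reduces to showing that there is no simple module in two situations. In both, $h\ge2$ and $\delta$ is the minimal imaginary root of an extended Dynkin quiver.

(I) The quiver is extended Dynkin, $q^\delta$ has order $m$, and $\alpha=hm\delta$.

(III) A vertex $\infty$ is joined to an extending vertex $0$, with $q_\infty=q^\delta=1$ and $\alpha=\epsilon_\infty+h\delta$.

The argument written there covers the star-shaped types, and type $\tilde A$ in (III), so we add the remaining ones. Let $x$ be an arrow between vertices with $\delta_v=2$ in type $\tilde D$, or any arrow in type $\tilde A$ in (I). We claim that if there is a simple module, then there is one with $x$ invertible.

If not, split off the head of $x$, with $\hat q_{\hat v}=1$. This only lengthens the extended Dynkin diagram. For every simple $M$ the indecomposable module $\hat M$ has a quotient of dimension vector $\epsilon_{\hat v}$. By Lemma~\ref{l:bound}, the composition factors of some $\hat M$ satisfy $\sum p(\beta_j)\ge p(\alpha)$. In (I) some $\beta_j$ is then a multiple of $\delta$. By \eqref{e:ext} this factor has no extensions with other simples, contradicting indecomposability. In (III) we have $p(\alpha)=h$. One factor has dimension vector $\epsilon_\infty+\gamma$ and $p=\gamma_0-\langle\gamma,\gamma\rangle$, while the others have $p(\beta)\le\beta_0$. This forces $\gamma\in\Z\delta$, and $\beta_0=0$ for all the real roots $\beta$ among the others. These real roots, counted with multiplicity, sum to a multiple of $\delta$, so there are none. But $\epsilon_{\hat v}$ is one, which proves the claim.

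Contracting arrows, we reach either type $\tilde D_4$, which is star-shaped, or one vertex with an invertible loop $x$. In the latter case $x$ and $1+xx^*$ commute up to a primitive $m$th root of unity, so simple modules have dimension $m$.

Necessity follows for every $K$ of characteristic zero, since the algebraic closure of the field generated by the $q_v$ embeds in $\C$. In positive characteristic, lift $q$ to the Witt vectors of $K$ by Teichm\"uller representatives. This does not change $R_q^+$. The products of factors take values in the smooth group scheme $\{(g_v):\prod\det g_v=1\}$. So $\Rep(\Lambda^q,\alpha)$ is locally defined over the Witt vectors by $\alpha\cdot\alpha-1$ equations, and at a simple module this is exactly the codimension of the special fibre in its ambient space. Hence that point lies in the closure of the generic fibre. As absolute simplicity is an open condition, there is a simple module in characteristic zero, and $\alpha\in\Sigma_q$.
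\end{proof}

The following lemma will put modules in general position.

\begin{lem}\label{l:general}
Let $\alpha\in\Sigma_q$ and split a vertex $v$. Suppose that $\hat v=v_0,v_1,\dots,v_l$ are different from $v$, span a full subquiver of Dynkin type $A$, and satisfy $(\hat\beta,\epsilon_{v_j})=0$ for all $\beta\in\Z^I$ with $q^\beta=1$. Put $\rho=\sum_j\epsilon_{v_j}$ and take the unique $\hat q$ with $\hat q^\rho=1$. Then $\hat M$ is simple for all $M$ in a dense open subset of $\Rep(\Lambda^q,\alpha)$.
\end{lem}

\begin{proof}
By Lemma~\ref{l:bound} it is enough to show that $\hat\alpha\in\Sigma_{\hat q}$. It is a root by Lemma~\ref{l:elim}. Any $\gamma\in R^+_{\hat q}$ is uniquely of the form $\hat\beta-j\rho$, and $q^\beta=1$. If $\beta=0$, then $\gamma=\rho$. Otherwise $\hat\beta$ is not supported on $v_0,\dots,v_l$, where the form is definite, so it has a positive coordinate. Lemmas~\ref{l:string} and~\ref{l:elim} then give $\beta\in R_q^+$, and $p(\gamma)=p(\beta)-j^2$.

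Consider a non-trivial decomposition $\hat\alpha=\sum\gamma$. The corresponding vectors $\beta$ sum to $\alpha$. If at least two are non-zero, then $\sum p(\gamma)<p(\alpha)$ because $\alpha\in\Sigma_q$. If only one is non-zero, the summands are $\hat\alpha-j\rho$ and $j\ge1$ copies of $\rho$, so $\sum p(\gamma)=p(\alpha)-j^2$.
\end{proof}

\section{Flags and Stokes data}\label{s:stokes}

We consider flags $0=F_0\subseteq\dots\subseteq F_N=V$, allowing equalities. Two flags $F,F'$ differ by the \emph{crossing} $\sigma_i$ if they agree away from step $i$, and $F_i/F_{i-1}$ and $F'_i/F_{i-1}$ are complementary in $F_{i+1}/F_{i-1}$. Their graded pieces are then identified, with two of them exchanged. We call this \emph{transport}.

Given $g\in\GL(V)$ and a word $B$ in the $\sigma_i$, a \emph{$B$-structure} on $(V,g)$ is a chain of flags from some $F$ to $gF$ whose crossings spell $B$. Transport and $g$ make the graded pieces into a local system on the closure of the braid $B$. A chain for a half twist $\Delta$ is the same as a pair of \emph{opposite} flags, meaning that $F_i\oplus F'_{N-i}=V$ for all $i$. It follows that braid relations, and cyclic rotations of $B$, give equivalent categories, compatibly with $(V,g)$ and the graded local system.

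A \emph{front} is a finite family of real functions on finite covers of the circle whose branches have disjoint $1$-jets. After a small perturbation their graphs give a word $B$, and a generic deformation of the front changes $B$ only by the moves above. A set of exponents gives the front $\operatorname{Re}f$ on a large circle $|z|=\text{const}$.

We use the Riemann--Hilbert correspondence of Deligne and Malgrange in the following form; see \cite[Chapter IV]{Mal}, \cite{Botop} and \cite{STWZ}. \emph{Connections on $X\setminus D$ with exponents in the given sets are equivalent to local systems on $X\setminus D$ equipped, at each point of $D$, with a structure for the corresponding front on the local monodromy $(V,g)$. The graded local systems give the formal monodromies.}

For coprime positive integers $a,r$, an \emph{$(a,r)$-structure} on $(V,g)$ consists of subspaces $L_j,H_j$ $(j\in\Z)$ with
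\begin{gather*}
gL_j=L_{j+a},\qquad gH_j=H_{j+a},\\
L_{j+1},\dots,L_{j+r-1}\subseteq H_j,\qquad H_j\oplus L_j=V=H_j\oplus L_{j+r}.
\end{gather*}
By triangularity $V=L_{j+1}\oplus\dots\oplus L_{j+r}\oplus(H_{j+1}\cap\dots\cap H_{j+r})$. Put $U_j=V/(L_{j+1}+\dots+L_{j+r})$. We have isomorphisms $\tau\colon L_j\to L_{j+r}$ through $V/H_j$, and $\tau\colon U_{j-1}\to U_j$ by choosing representatives in $H_j$. The \emph{graded spaces} are $W=L_0$ and $U=U_0$, with automorphisms $h=\tau^{-a}g^r$ and $h_0=\tau^{-a}g$.

\begin{lem}\label{l:word}
An $(a,r)$-structure is the same as a $B_r^a$-structure, where $B_r=\sigma_1\cdots\sigma_{r-1}\sigma_r^2$ on $r+1$ strands. Moreover
\[ \det g=(-1)^{(r-1)\dim W}\det h\det h_0. \]
\end{lem}

\begin{proof}
Extend a $B_r^a$-structure periodically using $g$. Let $F^j$ be the flag after $j$ copies of $B_r$, and put $L_{j+1}=F^j_1$. The crossings $\sigma_1,\dots,\sigma_{r-1}$ say that $F^{j-1}_{i+1}=L_j\oplus F^j_i$ for $i<r$, so $F^j_i=L_{j+1}\oplus\dots\oplus L_{j+i}$ for $i\le r$. Let $H_j$ be the subspace which appears between the two crossings $\sigma_r$ preceding $F^j$. These two crossings give exactly the conditions on $H_j$, and transport is $\tau$.

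Each crossing exchanges two factors in the identification of $\det V$ with the product of the determinants of the graded pieces. The formula follows, as $a(r-1)\equiv r-1$ modulo $2$.
\end{proof}

\begin{lem}\label{l:cable}
In the situation of \textup{(b)} in the introduction, a structure on $(V,g)$ for the front of $\E$ is equivalent to an $(a,r)$-structure together with structures on $(W,h)$ and $(U,h_0)$ for the fronts of $\E_W$ and $\E_U$. The formal monodromies are those of the latter two structures.
\end{lem}

\begin{proof}
Multiply the members of $\E_U$, and the non-leading terms of the other exponents, by a real number decreasing from $1$ towards $0$. On a large circle this is a deformation of fronts, by the maximality of $|c|$. The result consists of two thin cables. Their cores are the zero function and $\operatorname{Re}(cz^{a/r})$, and they carry the fronts of $\E_U$ and $\E_W$ respectively. A crossing of two cables is a crossing of the coarser flags under which the flags inside the two blocks correspond. It therefore remains to identify the front formed by the cores.

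The second core consists of translates of a cosine. We may deform it through periodic functions with exactly two critical points in each period, both non-degenerate, keeping the constant strictly between the critical values. Indeed, the derivative has opposite signs at the two points of a period where a value is taken, so the jets remain disjoint. Deform it to a function which falls slowly and rises very quickly, with the constant just below the maximum. Then, $a$ times around the circle, the lowest strand rises across all the others and falls back across the constant. This is the word $B_r^a$.
\end{proof}

\section{Changing the slope}\label{s:moves}

In this section the field is arbitrary, and all constructions are functorial. For an $(a,r)$-structure let $\pi_j\colon V\to U$ be the projection to $U_j$ followed by $\tau^{-j}$. Then $\pi_j$ kills $L_{j+1},\dots,L_{j+r}$, it agrees with $\pi_{j-1}$ on $H_j$, and $\pi_{j+a}g=h_0\pi_j$. Our first construction imitates the local Fourier transform.

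\begin{lem}\label{l:fourier}
Fix $t\in K^*$. An $(a,r+a)$-structure on $(V,g)$ is equivalent to an $(a,r)$-structure on $(V,g)$, say with graded spaces $(W,h')$ and $(U',h_0')$, together with maps $x\colon U\to U'$ and $x^*\colon U'\to U$ such that $h'_0=t(1+xx^*)$ and
\begin{equation}\label{e:open}
(x,\pi_1,\dots,\pi_a)\colon U\oplus L_1\oplus\dots\oplus L_a\longrightarrow U'
\end{equation}
is invertible. The $(a,r+a)$-structure has graded spaces $W$ and $U$, with $h=(-t)^ah'$ and $h_0=t(1+x^*x)$.
\end{lem}

\begin{proof}
Start with an $(a,r+a)$-structure $(L_j,H_j)$. Identify $V/H_j$ with $V/H_{j+a}$ by $t^{-1}g$, giving spaces $Y_j$ for $j\in\Z/a\Z$, and let $Y$ be their direct sum. The projections $y_j\colon V\to Y_j$ satisfy $y_{j+a}g=ty_j$. The map $y_j-y_{j-a}$ kills $L_{j+1},\dots,L_{j+r-1}$, equals $y_j$ on $L_j$, and equals $-t^{-1}y_jg$ on $L_{j+r}$. So the $L_j$ and the spaces $H'_j=\Ker(y_j-y_{j-a})$ form an $(a,r)$-structure. Its transport on the $L_j$ is $-tg^{-1}\tau$, whence $h=(-t)^ah'$.

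The map $\eta_j=y_{j-a+1}+\dots+y_j\colon V\to Y$ kills $L_{j+1},\dots,L_{j+r}$, and agrees with $\eta_{j-1}$ on $H'_j$. Thus $\eta_j=\eta\pi_j$ for a single map $\eta\colon U'\to Y$, and $\eta h'_0=t\eta$. Let $x$ be the inclusion of $\Ker\eta$, and let $x^*=t^{-1}h_0'-1$. As $\eta_j$ maps $L_j$ isomorphically to $Y_j$, the map \eqref{e:open} is invertible. By triangularity $\eta_j$ is bijective on $L_{j-a+1}\oplus\dots\oplus L_j$, so $\Ker\eta_j/(L_{j+1}+\dots+L_{j+r})$ is identified with the space $U_{j-a}$ of the original structure. These identifications respect transport, because $\Ker\eta_{j-1}\cap H'_j\subseteq H_{j-a}$. Thus $(U,h_0)$ is the restriction of $h_0'$ to $\Ker\eta$.

Conversely, start with $(L_j,H'_j)$ and $x,x^*$. Let $\eta_j$ be $\pi_j$ followed by the projection to $Y=U'/xU$, so $\eta_{j+a}g=t\eta_j$. By \eqref{e:open}, $\eta_j$ is injective on $L_j$, and $Y$ is the direct sum of the spaces $Y_j=\eta_jL_j$ for $j\in\Z/a\Z$. The map $\eta_j-\eta_{j-1}$ has kernel $H_j'$ and image $Y_j$. Hence $\eta_j,\dots,\eta_{j+a-1}$ have the same component $y_j$ in $Y_j$, and $y_j-y_{j-a}=\eta_j-\eta_{j-1}$. Now $y_j$ kills $L_{j+1},\dots,L_{j+a+r-1}$. It equals $\eta_j$ on $L_j$ and $\eta_{j+a-1}-\eta_{j+a}$ on $L_{j+a+r}$, so maps both isomorphically to $Y_j$. Thus $H_j=\Ker y_j$ defines an $(a,r+a)$-structure. These formulas also show that the two constructions are inverse.
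\end{proof}

The other two constructions use the standard identity $B_r^r=\Delta^2$ in the positive braid monoid. The next one splits off a regular singularity; compare the unfolding of unramified singularities by Hiroe and Yamakawa \cite{HY}.

\begin{lem}\label{l:unfold}
Fix $t_1,\dots,t_{r+1}\in K^*$. An $(a+r,r)$-structure on $(V,g)$ is equivalent to a factorisation $g=g'A$, an $(a,r)$-structure on $(V,g')$, and a flag $V=T_0\supseteq\dots\supseteq T_{r+1}=0$ with $(A-t_i)T_{i-1}\subseteq T_i$, such that
\[ V=T_i\oplus L_1\oplus\dots\oplus L_i\qquad(1\le i\le r). \]
The graded spaces are the same, with $h=t_1\cdots t_rh'$ and $h_0=t_{r+1}h'_0$.
\end{lem}

\begin{proof}
We have $B_r^{a+r}=\Delta^2B_r^a$. So a structure consists of flags $F,T,F'$, with $T$ opposite to the other two, and a $B_r^a$-chain from $F'$ to $gF$. The unipotent radical of the stabiliser of $T$ acts simply transitively on the flags opposite to $T$. Hence there is a unique $A$ with $(A-t_i)T_{i-1}\subseteq T_i$ and $AF=F'$. The chain then runs from $F'$ to $g'F'$, where $g'=gA^{-1}$. Conversely, we recover $F$ as $A^{-1}F'$. On the $i$th graded piece of $F$ the map $A$ is $t_i$ times transport, which gives the last claim.
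\end{proof}

As usual we encode $(A,T)$ by an arm $V\leftarrow T_1\leftarrow\dots\leftarrow T_r$, where $x_i$ is the inclusion and $x_i^*=t_i^{-1}A-1$. Then $A=t_1(1+x_1x_1^*)$, and the product of the factors at $T_i$ is $t_i/t_{i+1}$.

The third construction combines the opening of crossings, as in \cite{CGGS}, with a factorisation of the big cell, as in \cite{Bo}.

\begin{lem}\label{l:inside}
Let $a\ge r$. Consider representations of the double of $G(a,r)$ in which all the $1+xx^*$, the loops of $G(a,r)$, and the map $W^r\oplus U\to V$ are invertible. These are equivalent to a full subcategory of the $(a,r)$-structures. For a suitable ordering, the products of the factors at $V,W,U$ are $g$, $(-1)^{r-1}h^{-1}$ and $h_0^{-1}$. The subcategory is closed under subobjects, contains all structures with $W=0$, and is everything if $a=r=1$.
\end{lem}

\begin{proof}
Rotate the word to $\Delta B_r^{a-r}\Delta$, and let $E$ be the initial flag. We regard $\sigma_1,\dots,\sigma_{r-1}$ and $\sigma_r^2$ as the letters of $B_r^{a-r}$. Take the subcategory in which the flag following each letter is opposite to $E$. It clearly has the last three properties.

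We remove the letters from left to right. For the first letter, work in the subquotient in which the flags change. It has the form $P\oplus R$, where $P$ comes from the flag following the letter, and $R$ is induced by $E$.

If the letter is $\sigma_i$, the preceding flag is given by a complement to both $P$ and $R$. This is the graph of an arbitrary isomorphism $\zeta\colon P\to R$. Compared with the shorter word, transport is altered by $\zeta\colon P\to R$ and $-\zeta^{-1}\colon R\to P$.

If the letter is $\sigma_r^2$, the two preceding flags are given by the graphs of maps $x^*\colon P\to R$ and $-x\colon R\to P$. The only condition is that $1+xx^*$ be invertible. Transport is altered by $1+xx^*$ on $P$, a strand of $W$, and by $(1+x^*x)^{-1}$ on $R$, the strand of $U$.

We are left with a $\Delta^2$-structure $E,F,gE$. The flags $E,F$ split $V$ as $Y_1\oplus\dots\oplus Y_{r+1}$, say with inclusions $x_i$. The remaining condition is that $g$ be a block lower unitriangular matrix times an invertible block upper triangular one. Given maps $x_i^*\colon V\to Y_i$, write the block matrix $(x_i^*x_j)$ as $N_-+N_+$, with $N_-$ strictly lower triangular and $N_+$ upper triangular. Then
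\[ (1+x_{r+1}x_{r+1}^*)\cdots(1+x_1x_1^*)=(1-N_-)^{-1}(1+N_+). \]
So $g$ is equivalent to maps $x_i^*$ with $1+x_i^*x_i$ invertible, and $1+x_i^*x_i$ is the monodromy on $Y_i$.

Now reassemble the graded local systems. Each $\zeta$ attaches a band to the $r$ annuli around the strands of $W$. We obtain a local system on an oriented surface, with one point of monodromy $-1$ on each band. The surface has $r$ inner boundary circles, and one hole for each letter $\sigma_r^2$. Its outer boundary is the single circle carrying $(W,h)$, so it is connected. There are $(a-r)(r-1)$ bands, so its genus is $(r-1)(a-r-1)/2$.

The standard presentation of the fundamental group identifies the relevant fibres with $W$. It expresses $(-1)^{r-1}h^{-1}$ as the product of $r$ factors $(1+x_i^*x_i)^{-1}$, of $a-r$ factors $1+xx^*$, and of one arbitrary commutator for each handle. An invertible loop $x$ with its reverse is the same as a pair $x$ and $J=1+xx^*$ in $\GL(W)$, and contributes $Jx^{-1}J^{-1}x$. The same argument, without bands, applies to $U$.
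\end{proof}

\section{Networks}\label{s:networks}

A \emph{network} $\NN$ is a quiver with parameters $q_v\in K^*$, together with finitely many \emph{cells}. Each cell has a type $(a,r)$ and three distinct vertices $V,W,U$. A representation assigns spaces to the vertices and maps $x,x^*$ to the arrows, as in section~\ref{s:mpa}. To each cell it assigns an automorphism $g$ of the space at $V$ and an $(a,r)$-structure for it, whose graded spaces are identified with the spaces at $W$ and $U$. The cell contributes factors $g,h^{-1},h_0^{-1}$ at $V,W,U$. The product of all factors at each vertex $v$, in a fixed order, must be $q_v$. A \emph{subobject} is a morphism which is injective at every vertex, and this defines simple representations.

Let $Q(\NN)$ be obtained by replacing each cell by $G(a,r)$. Dimension vectors extend uniquely to elements of the lattice $\Gamma(\NN)$ defined by \eqref{e:lattice}. On this lattice put
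\[ \chi(\beta)=\prod_{v\in\NN}q_v^{\beta_v}\prod_{\text{cells}}(-1)^{(r-1)\beta_W}. \]
By Lemma~\ref{l:word}, every representation has $\chi(\dimv M)=1$. Define $\Sigma(\NN)$ in the same way as $\Sigma_q$, using the positive roots of $Q(\NN)$ which lie in $\Gamma(\NN)$ and satisfy $\chi=1$.

\begin{thm}\label{t:network}
Over an algebraically closed field, $\NN$ has a simple representation of dimension vector $\alpha$ if and only if $\alpha\in\Sigma(\NN)$. In this case there is one in which all loops of $\NN$ are invertible.
\end{thm}

The representations in question form a constructible set, so we may enlarge $K$. Each lemma of section~\ref{s:moves} replaces a cell by other data, giving a new network $\NN'$; we absorb the scalars in its formulas into $q_V,q_W,q_U$. Before using Lemma~\ref{l:inside} we also introduce a scalar $t$, by changing $(g,h,h_0)$ to $(tg,t^rh,th_0)$. \emph{We always take the new scalars to be algebraically independent over the field generated by the earlier parameters.}

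There is a natural embedding $\Gamma(\NN)\subseteq\Gamma(\NN')$, and the formulas show that $\chi'$ restricts to $\chi$. The exponents of the new scalars in $\chi'(\beta)$ are
\[
\begin{array}{ll}
\beta_U+a\beta_W-\beta_{U'}&\text{for Lemma~\ref{l:fourier},}\\
\beta_W+\beta_{T_i}-\beta_{T_{i-1}}\ (1\le i\le r)\text{ and }\beta_U-\beta_{T_r}&\text{for Lemma~\ref{l:unfold},}\\
\beta_V-r\beta_W-\beta_U&\text{for Lemma~\ref{l:inside}.}
\end{array}
\]
These are the equations defining $\Gamma(\NN)$ in $\Gamma(\NN')$, so
\begin{equation}\label{e:kernel}
\Ker\chi'=\Ker\chi.
\end{equation}

In each case we have an equivalence between full subcategories of representations of $\NN$ and $\NN'$, and both are closed under subobjects. Indeed, the subcategory for $\NN'$ is defined by the invertibility of certain natural maps. On a subobject these are injective, and their source and target have equal dimension by \eqref{e:kernel}. All spaces belonging to the cell or its replacement embed naturally in $V$, so subobjects correspond. Thus \emph{the equivalences preserve simplicity in both directions}.

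Lemmas~\ref{l:fourier} and~\ref{l:inside} do not change $Q(\NN)$. For the remaining construction we have the following.

\begin{lem}\label{l:roots}
Suppose that $\NN'$ is obtained from $\NN$ by Lemma~\ref{l:unfold}. Then $Q(\NN)$ and $Q(\NN')$ have the same function $p$, and the same positive roots, on $\Gamma(\NN)$.
\end{lem}

\begin{proof}
Put $m=\beta_W$, $l=\beta_U$, $n=rm+l$, and $N=(r-1)m^2+2ml$. Using \eqref{e:lattice}, the arrows of $G(a,r)$ and its vertices $V_1,\dots,V_k$ contribute
\begin{multline*}
\tfrac12\bigl(n^2+l^2-(b^2+ka^2)m^2\bigr)+bnm+(a-b)(n-bm)m\\
+\tfrac12(b-1)(a-b-1)m^2=\tfrac12(n^2+m^2+l^2+aN)
\end{multline*}
to $p(\beta)$. The arm $T_1,\dots,T_r$ contributes $\frac12(n^2-rm^2-l^2)=\frac12rN$. The sum is the contribution of $G(a+r,r)$, which proves the first claim.

In $Q(\NN)$ we can eliminate $V$, using its arrows from $W$ and $U$. In $Q(\NN')$ we repeatedly eliminate a vertex of dimension $\beta_{V_j}+cm$, using one edge to $V_j$ and $c$ edges to $W$. Each of its other neighbours then gains one edge to $V_j$ and $c$ edges to $W$, and each unused edge to $W$ yields an edge between $W$ and $V_j$.

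First take $j=1$ and eliminate $V_0,T_1,\dots,T_b$ in turn, with $c=b,b-1,\dots,0$. Each of these $T_i$ has one unused edge to $W$. Afterwards $V_1$ is therefore joined to $W$ at least $b+(a-b)=a$ times. If $k>0$, it is also joined to $T_{b+1}$, so we can take $j=2$ and eliminate $V_1,T_{b+1},\dots,T_{b+a}$, with $c=a,\dots,0$. Then $V_2$ is joined to $W$ at least $a$ times. Continuing, we eliminate all of $V_0,\dots,V_k$ and $T_1,\dots,T_r$.

The two resulting quivers have the same vertices. By the calculation above they have the same quadratic form, so they have the same underlying graph. Now apply Lemma~\ref{l:elim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:network}]
For necessity we use induction on the sum of $a+r$ over the cells. If there are none, we have Theorem~\ref{t:quiver}. Otherwise apply to some cell Lemma~\ref{l:fourier} if $a<r$, Lemma~\ref{l:unfold} if $a>r$, and Lemma~\ref{l:inside} if $a=r=1$. In each case the equivalence is defined on all representations of $\NN$. So a simple representation gives one for $\NN'$, and $\alpha\in\Sigma(\NN')$. By \eqref{e:kernel} and Lemma~\ref{l:roots} we have $\Sigma(\NN')=\Sigma(\NN)$.

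Conversely, let $\alpha\in\Sigma(\NN)$. Apply Lemma~\ref{l:fourier} until every cell has $a\ge r$, and then apply Lemma~\ref{l:inside} to every cell. We obtain the quiver $Q(\NN)$ with a parameter $q$, and by \eqref{e:kernel} we have $\alpha\in\Sigma_q$, and $\beta\in\Gamma(\NN)$ whenever $q^\beta=1$.

Lemma~\ref{l:general} applies if we split off the head of a loop and take $l=0$. It also applies if we split off the factors of a piece $G(a,r)$ at its vertex $V$ and take the vertices $\hat V,V_1,\dots,V_l$, for any $0\le l\le k$. The required orthogonality follows directly from \eqref{e:lattice}. By Theorem~\ref{t:quiver} we can choose a simple $\Lambda^q$-module $M$ of dimension vector $\alpha$ for which all these modules $\hat M$ are simple. In particular, $\hat M$ has no non-zero map to a module of dimension vector $\rho$. For such a map would be injective, whereas $\rho$ vanishes at $v$ and $\hat M_v=\hat M_{\hat v}$, and a non-zero $\hat\alpha$ cannot be supported on the chain.

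Taking $l=0$ shows that the loops and the maps $W^b\oplus V_1\to V$ are surjective, and hence invertible. We can therefore undo the applications of Lemma~\ref{l:inside}. We next undo those of Lemma~\ref{l:fourier}, in each piece, for $U'=V_1,\dots,V_k$ in turn. We must check that \eqref{e:open} is surjective at each stage.

Suppose that it is not surjective for $U'=V_l$, and let $\phi\ne0$ be a linear form vanishing on its image. Then $\phi h'_0=t\phi$, so $\phi\pi_j$ kills $L_j$ for every $j\in\Z$. Hence $\psi=\phi\pi_j$ is independent of $j$, kills all the $L_j$, and satisfies $\psi g=t\psi$. Thus $\psi$ is a morphism to the structure on $(K,t)$ with $W=0$.

Apply to this morphism the equivalences already used for this piece, and extend its target by zero. As $\phi x=0$, we obtain a non-zero map from the restriction of $M$ to a representation $S$ of the double of $G(a,r)$. Here $S$ is one dimensional at $V_0,\dots,V_l$, is zero elsewhere, and satisfies the relations at $V_1,\dots,V_l$. Let $\hat q_{\hat V}$ be the product of its factors at $V_0$. Then $S$ is a $\Lambda^{\hat q}$-module of dimension vector $\rho$, so $\hat q^\rho=1$. Our map commutes with the products of factors at $V_0$, so it kills the reverse of the new arrow. It is therefore a non-zero homomorphism $\hat M\to S$, a contradiction.

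Thus $M$ comes from a representation of $\NN$, which is simple and has invertible loops.
\end{proof}

\section{The Deligne--Simpson Problem}\label{s:dsp}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Construct a network $\NN$ as in the introduction, using a cell in place of each $G(a,r)$, so that $Q(\NN)=Q$ and $\Gamma(\NN)=\Gamma$. At $*$ we order the factors as in the standard presentation of the fundamental group of $X\setminus D$. Put $q_{[i,j]}=\xi_{ij}/\xi_{i,j+1}$ for $j\ge1$. At any other vertex $v$, let $q_v$ be the product of $\xi_{i1}^{-1}$ over the $i$ with $v=[i,0]$. Then $\chi(\beta)=1/\xi^{[\beta]}$.

Consider a representation with invertible loops, and write $x_{ij}$ for the arrows in the $i$th arm. By Lemma~\ref{l:cable} and the Riemann--Hilbert correspondence it gives a connection, whose formal monodromies are $A_i=\xi_{i1}(1+x_{i1}x_{i1}^*)$.

Suppose that it is simple of dimension vector $\alpha$. We argue as in \cite[Lemma 8.3]{CBS}. The kernels of the maps $x_{i1}\cdots x_{ij}$ form a subobject supported on the arms. The images of the maps $x_{ij}^*\cdots x_{i1}^*$, together with all the other spaces, form another. So the $x_{ij}$ are injective and the $x^*_{ij}$ are surjective. Hence $\rank(A_i-\xi_{i1})\cdots(A_i-\xi_{ij})=\alpha_{ij}$, and $A_i\in C_i$. Any subconnection gives a subobject, by placing the images of these products on the arms, so the connection is irreducible.

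Conversely, an irreducible connection with the given formal types yields in this way a representation of dimension vector $\alpha$. A subobject gives a subconnection, so it is zero or everything away from the arms. It is then zero or everything on the arms too, since the $x_{ij}$ are injective and the $x_{ij}^*$ are surjective. The result now follows from Theorem~\ref{t:network}.
\end{proof}

Only the Riemann--Hilbert correspondence used the complex numbers. The same criterion therefore holds for Stokes data over any algebraically closed field $K$, and in particular for the equation $A_1\cdots A_k=1$ in $\GL_n(K)$.

Finally, suppose that $X=\PP^1$ and that there is just one irregular point, with unramified exponents. Every piece is then some $G(a,1)$, with arrows $W\to V\leftarrow U$ and $a-1$ arrows between $W$ and $U$. Eliminate all the vertices $V$, starting from $*$. What remains has a vertex for each exponent at the irregular point, with its arm, and $\deg(f-f')-1$ edges between the vertices for $f\ne f'$. The arm of each regular singularity is joined to all of these vertices, and $\Gamma$ becomes the whole root lattice. By Lemma~\ref{l:elim}, Theorem~\ref{t:main} holds for this graph with no lattice restriction. For a single singular point with exponents of degree at most two it is a supernova graph. In view of the identification in \cite{Bo} of the associated multiplicative quiver varieties with wild character varieties, this proves \cite[Conjecture 11.4]{Bo}.

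\begin{thebibliography}{99}
\bibitem{Ar} D. Arinkin, Rigid irregular connections on $\PP^1$, Compos. Math. 146 (2010).
\bibitem{Bosl} P. Boalch, Simply-laced isomonodromy systems, Publ. Math. IH\'ES 116 (2012).
\bibitem{Bo} P. Boalch, Global Weyl groups and a new theory of multiplicative quiver varieties, Geom. Topol. 19 (2015); arXiv:1307.1033.
\bibitem{Botop} P. Boalch, Topology of the Stokes phenomenon, Proc. Sympos. Pure Math. 103 (2021).
\bibitem{BY} P. Boalch and D. Yamakawa, Diagrams for nonabelian Hodge spaces on the affine line, C. R. Math. 358 (2020).
\bibitem{CGGS} R. Casals, E. Gorsky, M. Gorsky and J. Simental, Algebraic weaves and braid varieties, arXiv:2012.06931.
\bibitem{CBn} W. Crawley-Boevey, Normality of Marsden--Weinstein reductions for representations of quivers, Math. Ann. 325 (2003).
\bibitem{CBipb} W. Crawley-Boevey, Indecomposable parabolic bundles and the existence of matrices in prescribed conjugacy class closures with product equal to the identity, Publ. Math. IH\'ES 100 (2004).
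\bibitem{CBH} W. Crawley-Boevey and A. Hubery, The Deligne--Simpson Problem, arXiv:2509.11998.
\bibitem{CBS} W. Crawley-Boevey and P. Shaw, Multiplicative preprojective algebras, middle convolution and the Deligne--Simpson problem, Adv. Math. 201 (2006).
\bibitem{HLR} T. Hausel, E. Letellier and F. Rodriguez-Villegas, Arithmetic harmonic analysis on character and quiver varieties, Duke Math. J. 160 (2011); II, Adv. Math. 234 (2013).
\bibitem{Hen} L. Hennecart, The Deligne--Simpson problem via 2-Calabi--Yau categories, arXiv:2604.06991.
\bibitem{Hi} K. Hiroe, Linear differential equations on the Riemann sphere and representations of quivers, Duke Math. J. 166 (2017).
\bibitem{HY} K. Hiroe and D. Yamakawa, Unfolding of wild character varieties, arXiv:2511.01221.
\bibitem{Hua} J. Hua, Counting representations of quivers over finite fields, J. Algebra 226 (2000).
\bibitem{JY} K. Jakob and Z. Yun, A Deligne--Simpson problem for irregular $G$-connections over $\PP^1$, preprint (2023).
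\bibitem{Kac} V. G. Kac, Root systems, representations of quivers and invariant theory, Lecture Notes in Math. 996, Springer, 1983.
\bibitem{Kacbook} V. G. Kac, Infinite dimensional Lie algebras, 3rd ed., Cambridge Univ. Press, 1990.
\bibitem{KW} M. Kamgarpour and B. Whitbread, Counting points on braid varieties and the Deligne--Simpson problem, arXiv:2603.20499.
\bibitem{KLMNS} M. Kulkarni, N. Livesay, J. Matherne, B. Nguyen and D. Sage, The Deligne--Simpson problem for connections on $\mathbb G_m$ with a maximally ramified singularity, Adv. Math. 408 (2022).
\bibitem{Mac} I. G. Macdonald, Symmetric functions and Hall polynomials, 2nd ed., Oxford Univ. Press, 1995.
\bibitem{Mal} B. Malgrange, \'Equations diff\'erentielles \`a coefficients polynomiaux, Birkh\"auser, 1991.
\bibitem{Sco} T. Scognamiglio, Cohomology of non-generic character stacks, J. \'Ec. polytech. Math. 11 (2024).
\bibitem{STWZ} V. Shende, D. Treumann, H. Williams and E. Zaslow, Cluster varieties from Legendrian knots, Duke Math. J. 168 (2019).
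\bibitem{Shu} C. Shu, The tame Deligne--Simpson problem, arXiv:2509.11841.
\bibitem{Shu2} C. Shu, The irreducibility of tame character varieties, arXiv:2611.33976.
\bibitem{Wie} M. Wiedemann, Quiver representations of maximal rank type and an application to representations of a quiver with three vertices, Bull. Lond. Math. Soc. 40 (2008).
\end{thebibliography}

\end{document}
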